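# Relative braid group symmetries of all quantum symmetric pairs, and their Kohno–Drinfeld theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the relative braid group action on the coideal subalgebra $U^\imath$ of every quantum symmetric Kac–Moody pair, on its integrable modules, and on its integral form. This proves a conjecture of Wang and Zhang. For every symmetric pair of finite type, we show that this action is the monodromy of a boundary Casimir connection. For split pairs this is a conjecture of Bodish and Kalmykov, previously known for $\mathfrak{so}_m\subset\mathfrak{sl}_m$.

## 1. Introduction

Lusztig's braid group operators act on every Kac–Moody quantum group $U$, and they act integrally on its integrable modules. By a theorem of Toledano Laredo [TL], they are the monodromy of the Casimir connection. For the Letzter–Kolb coideal subalgebras $U^\imath\subset U$, the following was known.

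- **The algebra.** Kolb and Pellegrini [KP] conjectured a relative braid group action in finite type. Dobson [Do] constructed it in type AIII/AIV. Wang and Zhang [WZ1] treated all finite types, using type-by-type computations in rank two. They conjectured that their symmetries exist and satisfy the braid relations in arbitrary Kac–Moody type. Zhang [Zh] proved this for (locally) quasi-split diagrams.
- **Modules and integrality.** Wang and Zhang [WZ2] constructed integral actions on integrable $U^\imath$-modules in (locally) quasi-split type. In finite type, Lu, Yang and Zhang [LYZ] proved integrality on the modified algebra over $\mathbb Z[q^{\pm1/2}]$.
- **Monodromy.** Bodish and Kalmykov defined a boundary Casimir connection for split pairs, and conjectured that its monodromy is the relative braid group action [BK, Conjecture 8.10]. Bodish and Motorin [BM] proved this for $\mathfrak{so}_m\subset\mathfrak{sl}_m$ by Howe duality. They asked for such a connection for general pairs, and for an explanation of the formula $\mathbf t_i=\Upsilon_iT_i$ in terms of connections.

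Theorems A, B and C below remove these restrictions on the Satake diagram, and answer both questions of [BM]. Theorem C concerns finite type and a formal parameter. We do not give closed formulas in $\imath$divided powers like those of [WZ2].

The proofs rest on two observations. First, $U^\imath$ can be recognized as the stabilizer of the spherical functionals. Second, $\mathbf t_i=\Upsilon_iT_{r_i}$ is the factorization of a monodromy operator into a Stokes factor and a formal monodromy.

The formula for $\mathbf t_i$ comes from [WZ1]. Meereboer [Me] proved invariance of spherical functions under these operators in finite type. The construction of twists from Stokes data is due to Toledano Laredo and Xu [TL, TX]. The cyclotomic system used in §8 was studied by Xu [Xu].

## 2. Statements

### 2.1. Notation and quoted results

We follow [Lu]. Let $\mathbb F\supset\mathbb Q(q^{1/2})$ be an algebraically closed field. Let $U$ be the quantum group over $\mathbb F$ of a symmetrizable Cartan datum $I$ and a root datum $(Y,X)$, with linearly independent simple roots $\alpha_k$ and coroots $h_k$. Write $Q$ for the root lattice and $\lambda_k=\langle h_k,\lambda\rangle$.

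On weight $\lambda$, the element $K_h$ ($h\in Y$) acts by $q^{\langle h,\lambda\rangle}$, and $K_\nu$ ($\nu\in Q$) acts by $q^{(\nu,\lambda)}$. With $K_k=K_{\alpha_k}$,
$$\Delta E_k=E_k\otimes1+K_k\otimes E_k,\qquad \Delta F_k=F_k\otimes K_k^{-1}+1\otimes F_k .$$
We write $T_w$ for Lusztig's $T'_{w,-1}$. Functions on $X$ act on weight modules by scalars on weight spaces.

A *Satake diagram* consists of a partition $I=I_\bullet\sqcup I_\circ$ into black and white nodes, with $I_\bullet$ of finite type, and an involution $\tau$ of the root datum. One requires $w_\bullet\alpha_j=-\alpha_{\tau j}$ for black $j$, and $\langle\rho_\bullet^\vee,\alpha_i\rangle\in\mathbb Z$ for white $i=\tau i$. Put $T_\bullet=T_{w_\bullet}$ and
$$\theta=-w_\bullet\tau,\qquad \breve X=(1-\theta)X,\qquad \breve Q=(1-\theta)Q .$$
The elements $\bar\alpha_i=\alpha_i-\theta\alpha_i=\bar\alpha_{\tau i}$, one for each white $\tau$-orbit, form a basis of $\breve Q$. For elements of $U$, *homogeneous* refers to the grading by $Q/\breve Q$. For modules, *graded* and *homogeneous* refer to $X_\imath=X/\breve X$.

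Let $U_\bullet$ be the subalgebra attached to $I_\bullet$, and let $U^{\imath0}$ be spanned by the $K_h$ with $\theta h=h$. The algebra $U^\imath$ is generated by $U_\bullet$, $U^{\imath0}$ and
$$B_i=F_i+\varsigma_i\,T_\bullet^{-1}(E_{\tau i})K_i^{-1}\qquad(i\in I_\circ).$$
Here $\varsigma_i\in\mathbb F^\times$, and $\varsigma_i=\varsigma_{\tau i}$ if $(\alpha_i,\theta\alpha_i)=0$. Put $B_j=F_j$ for black $j$.

Call a white node $i$ *finite* if $J=I_\bullet\cup\{i,\tau i\}$ has finite type. For such $i$, let $w_J$ be the longest element and put $r_i=w_Jw_\bullet$. The datum $J$, with the same $X$ and $Y$, defines $U^\imath_J\subset U_J$. We use the following known facts.

**(F1)** [Ko, §§5–6] We have $\Delta(U^\imath)\subset U^\imath\otimes U$. If monomials $F_{\mathbf j}$ form a basis of $U^-$, then the corresponding $B_{\mathbf j}$ form a basis of $U^\imath$ as a right $U_\bullet^+U^{\imath0}$-module.

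**(F2)** [AV; WZ1, §3] Let $\sigma$ be the anti-involution fixing $E_k,F_k$ and inverting $K_h$. Put $B_k'=\sigma\tau(B_{\tau k})$, so $B_i'=F_i+\varsigma_{\tau i}K_iT_\bullet(E_{\tau i})$ for white $i$. There is a unique series $\Upsilon\in1+\prod_{\nu>0}U_\nu^+$ that commutes with $U_\bullet U^{\imath0}$ and satisfies $B_k\Upsilon=\Upsilon B_k'$. By uniqueness, its weights lie in $\breve Q$. Its part $\Upsilon_i$ with weights in $\mathbb N\bar\alpha_i$ satisfies the same relations for $k\in J$.

**(F3)** [RV, §4] The element $w_J$ commutes with $w_\bullet$ and $\tau$, and $r_i$ permutes the black simple roots. The $r_i$ are Coxeter generators of a group $W^\circ$, and lengths in $W$ add along its reduced words. By the rank one classification, there are two possibilities when $\tau i\ne i$. Either $i,\tau i$ are isolated nodes of $J$, or they are the ends of a component $A_n$ with $n\ge2$. In the second case, called *type AIV*, $\bar\alpha_i$ is the highest root and $r_i$ is its reflection.

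**(F4)** [Lu, §§4.1, 5.3 and Part VI] We have $\Delta(T_w)=\Theta_w(T_w\otimes T_w)$ with $\Theta_w\in1+\prod_{\nu>0} U^-_{-\nu}\otimes U^+_\nu$. Here $\nu$ runs over sums of positive roots made negative by $w^{-1}$. On $U_J$ we have $\Delta(x)\Theta_{w_J}=\Theta_{w_J}\bar\Delta(x)$, where $\bar\Delta=(\sigma\otimes\sigma)\Delta\sigma$. If $k\in J$ and $w_J\alpha_k=-\alpha_{k^*}$, then
$$T_{w_J}(E_k)=-K_{k^*}^{-1}F_{k^*},\qquad T_{w_J}(F_k)=-E_{k^*}K_{k^*}.$$

### 2.2. The algebraic theorems

For finite $i$ not of type AIV, put $z_i=-\varsigma_iq^{(\alpha_i,\bar\alpha_i)/2}$. In type AIV, let $z_i=z_{\tau i}$ be either square root of $\varsigma_i\varsigma_{\tau i}q^{(\alpha_i,\bar\alpha_i)}$. Choose a character $a$ of $X$, trivial on the black root lattice $Q_\bullet$, with $a(\alpha_i)=a(\alpha_{\tau i})=a_i$ and $a_i^2=z_i$. Define
$$\mathbf t_i=\Upsilon_i\,a\,T_{r_i}\,a^{-1}.$$
This operator acts on every integrable $U$-module, because such a module is a sum of finite-dimensional $U_J$-modules.

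**Theorem A.** *Take any Satake diagram and any parameters.*

1. *There is a unique automorphism $\mathbf T_i$ of $U^\imath$ with $\mathbf T_i(x)\,\mathbf t_i=\mathbf t_i\,x$ on all integrable $U$-modules.*
2. *The $\mathbf t_i$ satisfy the braid relations of $W^\circ$. Together with the $T_j$ for black $j$, they define actions of $\mathrm{Br}(W_\bullet)\rtimes\mathrm{Br}(W^\circ)$ on these modules and on $U^\imath$.*
3. *If $w\in W^\circ$ and $w\alpha_j=\alpha_k$ with $j,k$ white, then $\mathbf T_w(B_j)=a(\alpha_j-\alpha_k)B_k$.*

The version for universal $\imath$quantum groups is deduced at the end of §5.

Call a $U^\imath$-module *integrable* if it is a graded subquotient of an integrable $U$-module. This includes the integrable modules of Watanabe [Wa]. Let $\mathcal A=\mathbb Z[q^{\pm1}]$.

**Theorem B.** *Take any Satake diagram.*

1. *The operators $\mathbf t_i^{\pm1}$ preserve all graded $U^\imath$-submodules of integrable $U$-modules. Hence Theorem A holds on all integrable $U^\imath$-modules, and $\mathbf t_i$ commutes with graded homomorphisms between them.*
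2. *Let $\varsigma_i\in\pm q^{\mathbb Z}$ be parameters as in Bao–Wang [BW], and let ${}_{\mathcal A}\dot U^\imath$ be their integral form. There is a function $\xi_i:X_\imath\to\mathbb F^\times$ such that $\xi_i\mathbf t_i$ normalizes ${}_{\mathcal A}\dot U^\imath$. It maps every ${}_{\mathcal A}\dot U^\imath$-submodule of an integrable module onto itself. The rescaled operators can be chosen to satisfy the braid relations if $\varsigma_i=\varsigma_j$ whenever $r_ir_j$ has order $3$.*

### 2.3. The monodromy theorem

Let $I$ have finite type. Let $G$ be the simply connected group, with Lie algebra $\mathfrak g$ and maximal torus $T$. Let $n_w\in G$ be the value of $T_w$ at $q=1$, and let $\omega$ be the Chevalley involution.

Put $\epsilon_i=-1$ if $\langle2\rho_\bullet^\vee,\alpha_i\rangle$ is even. Otherwise $i$ has type AIV, and we choose $\epsilon_i=-\epsilon_{\tau i}=\pm\sqrt{-1}$. Choose $s\in T$, trivial on $Q_\bullet$, with $s(\alpha_{\tau i})=-\epsilon_i$. Then
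$$\theta=\operatorname{Ad}(s\,n_{w_\bullet}^{-1})\,\tau\omega$$
is an involution, and every involution of $\mathfrak g$ is conjugate to one of these [Ko, §2]. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $\mathfrak a=\mathfrak h\cap\mathfrak p$.

The group $K=G^\theta$ is connected, by Steinberg's theorem. It contains $n_{r_i}$, since $n_{r_i}$ is fixed by $\tau$ and $\omega$ and commutes with $n_{w_\bullet}$ and $s$. We take
$$\varsigma_i=\epsilon_i\,q^{-(\alpha_i,\bar\alpha_i)/2},\qquad a=1. \tag{2.1}$$
At $q=1$, the $B_i$ together with $\mathfrak g_\bullet$ and $\mathfrak h^\theta$ generate $\mathfrak k$ [Ko, §2].

Let $\Sigma\subset\mathfrak a^*$ be the restricted root system. For $\alpha\in\Sigma^+$ put $\kappa_\alpha=\sum_b x_bx^b\in U(\mathfrak k)$, where $x_b,x^b$ are dual bases of $\mathfrak k\cap(\mathfrak g_\alpha+\mathfrak g_{-\alpha})$. The *boundary Casimir connection* on $\mathfrak a_{\rm reg}$ is
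$$\nabla=d-\hbar\sum_{\alpha\in\Sigma^+}\kappa_\alpha\,d\log\alpha .$$

It is $N_K(\mathfrak a)$-equivariant, and it is flat by Kohno's criterion. Indeed, fix a codimension two intersection of walls, with centralizer $\mathfrak k'$ in $\mathfrak k$, and let $\mathfrak m$ be the centralizer of $\mathfrak a$ in $\mathfrak k$. The relevant $\kappa_\alpha$ lie in $U(\mathfrak k')^{\mathfrak m}$. They therefore commute with their sum, which is the difference of Casimir elements $C_{\mathfrak k'}-C_{\mathfrak m}$.

Fix $u=\mathrm iH$ with $H\in\mathfrak a_{\mathbb R}$ dominant and regular. Let $\gamma_i$ be the path $\frac12(u+r_iu)+\frac z2(u-r_iu)$, where $z$ runs from $1$ to $-1$ with a small detour above $0$. Let $P(\gamma_i)$ denote parallel transport. The monodromy representation of $\mathrm{Br}(W^\circ)$ on a $K$-module is generated by
$$\mu_i=P(\gamma_i)^{-1}n_{r_i}.$$

Put $q=e^{\pi\mathrm i\hbar}$. For a finite-dimensional $G$-module $V$, let $V_q$ be its quantum deformation over $\mathbb C[[\hbar]]$. Let $U^\imath_\hbar$ be the $\mathbb C[[\hbar]]$-algebra generated by the $B_k$, the black $E_j$, and $\mathfrak h^\theta$.

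**Theorem C.** *For every symmetric pair there are isomorphisms $\phi:V[[\hbar]]\to V_q$, natural in $V$ and equal to the identity modulo $\hbar$, with these properties.*

1. *$\phi$ carries the image of $U(\mathfrak k)[[\hbar]]$ onto the image of $U_\hbar^\imath$.*
2. *$\phi\mu_i\phi^{-1}=\mathbf t_i$ for all $i$.*

*Consequently, on every finite-dimensional $K$-module $N$, the monodromy of $\nabla$ is equivalent to the relative braid group action on the integrable $U^\imath_\hbar$-module deforming $N$.*

For the last sentence, embed $N$ in some $V$ and take $\phi(N[[\hbar]])$. By (1), this is the only integrable deformation up to isomorphism.

For split pairs, $\nabla$ is the connection of [BK] with $\hbar$ rescaled, and $\mathbf t_i$ is the $\imath$quantum Weyl group operator by [WZ2, Theorem B]. Either square root of $-1$ may serve as $\mathrm i$, which covers both orientation conventions.

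## 3. Recognizing $U^\imath$

A functional $f$ on a weight module is *spherical* if it vanishes on weights outside $\breve X$ and $f(bv)=\varepsilon(b)f(v)$ for $b\in U^\imath$, where $\varepsilon$ is the counit. By (F1), tensor products of spherical functionals are spherical.

Let $\breve X^+$ be the set of dominant elements of $\breve X$. It contains $(1-\theta)\nu$ for every dominant $\nu$. So it generates $\breve X$ and contains elements that are arbitrarily large on all white nodes. Its elements vanish on black coroots.

**Lemma 3.1.** *A highest weight $U$-module is generated over $U^\imath$ by its highest vector. For $\lambda\in\breve X^+$, the simple module $L(\lambda)$ has a unique spherical functional $f_\lambda$ with $f_\lambda(v_\lambda)=1$.*

*Proof.* In the Verma module, $B_{\mathbf j}v_\lambda$ equals $F_{\mathbf j}v_\lambda$ plus terms of higher weight. So (F1) gives
$$M(\lambda)\cong U^\imath\otimes_{U_\bullet^+U^{\imath0}}\mathbb Fv_\lambda. \tag{3.1}$$
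This proves generation and uniqueness.

For $\lambda\in\breve X^+$, it also gives a spherical functional $bv_\lambda\mapsto\varepsilon(b)$ on $M(\lambda)$, supported on the weights in $\lambda+\breve Q$. This descends to $L(\lambda)$ if it kills the singular vectors $F_k^{\lambda_k+1}v_\lambda$. A positive multiple $m\alpha_k$ lies in $\breve Q$ only if $\theta\alpha_k=-\alpha_k$ and $m$ is even. In that case $\lambda_k$ is even. Hence $(\lambda_k+1)\alpha_k\notin\breve Q$ for all $k$. ∎

In finite type with parameters (2.1), the vectors $B_{\mathbf j}v_\lambda$ span the standard lattice over the local ring at $q^{1/2}=1$. So $f_\lambda$ is regular there and specializes to a $K$-invariant functional $\bar f_\lambda$.

Consider operators $y$ defined on all direct sums of integrable modules $L(\lambda)$ and commuting with $U$-linear maps. Call $y$ a *stabilizer* if
$$(f\otimes1)\,y_{V\otimes W}=y_W\,(f\otimes1) \tag{3.2}$$
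for all such $V,W$ and all spherical $f\in V^*$. Stabilizers form an algebra, closed under inverses. The map $f\otimes1$ is $U^\imath$-linear, so this algebra contains $U^\imath$ and the $T_j$ for black $j$.

Put $\widehat U^{\ge0}=\prod_\nu U_\nu^+U^0$ and $\widehat U=U^-\otimes\widehat U^{\ge0}$. The algebra $\widehat U$ acts faithfully on $\bigoplus L(\lambda)$. For $y\in\widehat U$, equation (3.2) evaluated at $v\in V$ is thus an identity in $\widehat U$.

**Proposition 3.2.** *A homogeneous stabilizer in $\widehat U$ lies in $U^\imath$. If it lies in $\widehat U^{\ge0}$, then it lies in $U_\bullet^+U^{\imath0}$.*

*Proof.* First let $y=\sum x_{\nu,h}K_h$ with $x_{\nu,h}\in U_\nu^+$. Evaluate (3.2) for $f_\lambda$ at $v_\lambda$. Whenever $x_{\nu,h}\ne0$, we get $q^{(\nu,\lambda)+\langle h,\lambda\rangle}=1$ for all $\lambda\in\breve X^+$. This means $K_\nu K_h\in U^{\imath0}$.

Thus $h$ determines $\nu$ modulo $\theta$-fixed elements. By homogeneity, $h$ determines $\nu$. The second leg of $\Delta(x_{\nu,h}K_h)$ lies in $U^+K_h$, so each term is separately a stabilizer. It remains to show that $\nu\in Q_\bullet$.

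Suppose not. Choose a nonzero stabilizer $xK_h$ with $x\in U_\nu^+$, $\nu\notin Q_\bullet$, and $\nu$ of minimal height. For black $j$, the element $[x,F_j]K_h$ is a multiple of a $q$-commutator of $xK_h$ and $F_j$, so it is a stabilizer. In terms of Lusztig's skew derivations, $[x,F_j]$ is a nonzero multiple of $\mathsf r_j(x)K_j-K_j^{-1}\,{}_j\mathsf r(x)$ [Lu, 3.1.6]. Both terms give stabilizers, so minimality forces ${}_j\mathsf r(x)=0$. Hence $x$ is orthogonal to
$$N=\sum_{j\in I_\bullet}E_jU^+$$
for Lusztig's form [Lu, 1.2.13].

On the other hand, (3.2) with $W$ trivial gives $f_\lambda\circ x=0$. So $x$ kills $L(\lambda)_{\lambda-\nu}$, which means $x\in\sum_kE_k^{\lambda_k+1}U^+$. Taking $\lambda$ large on the white nodes gives $x\in N$. The form is anisotropic over $\mathbb Q(q)$ [Lu, 14.2.3], so it is nondegenerate on $N$. Thus $x=0$, a contradiction.

In general write $y=\sum F_{\mathbf j}y_{\mathbf j}$ with $y_{\mathbf j}\in\widehat U^{\ge0}$. Let $n$ be the largest length of a word $\mathbf j$ that occurs. Now $\Delta(F_{\mathbf j})$ equals $1\otimes F_{\mathbf j}$ plus terms with fewer $F$'s in the second leg. Comparing coefficients of $F_{\mathbf j}$ in (3.2) shows that $y_{\mathbf j}$ is a stabilizer when $|\mathbf j|=n$. So these $y_{\mathbf j}$ lie in $U_\bullet^+U^{\imath0}$. Subtract $\sum_{|\mathbf j|=n}B_{\mathbf j}y_{\mathbf j}$ and induct on $n$. ∎

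## 4. The rank one operator

**Proposition 4.1.** *The operator $\mathbf t_i$ is a stabilizer for the datum $J$. Hence, by restriction to $U_J$, it is a stabilizer for $I$.*

*Proof.* We work with finite-dimensional $U_J$-modules. It suffices to treat
$$\mathbf s=\mathbf t_iT_\bullet=\Upsilon_i\,\chi\,T_{w_J},\qquad \chi(\lambda)=a(\lambda-r_i\lambda).$$

**(a) Conjugation by $\mathbf sT_\bullet$ is an automorphism of $U_J^\imath$ that preserves the counit.** This is clear on $U_\bullet U^{\imath0}$. For $k\in\{i,\tau i\}$ put $l=\tau k^*$. The operators $T_{w_J}$ and $T_\bullet$ commute, so (F4) gives
$$T_{w_J}T_\bullet(B_k)=-\varsigma_kq^{(\alpha_l,\alpha_l)}\Big(F_l+\varsigma_k^{-1}q^{-(\alpha_l,\bar\alpha_l)}K_lT_\bullet(E_{\tau l})\Big)K_{\alpha_l+\theta\alpha_l}^{-1}.$$
Conjugation by $\chi$ multiplies the ratio of the two terms by $\chi(\bar\alpha_i)=z_i^2$. The inner coefficient becomes $\varsigma_{\tau k}$. This equals $\varsigma_{\tau l}$, because $l=k$ in type AIV and $\varsigma_i=\varsigma_{\tau i}$ otherwise. So the bracket becomes a multiple of $B_l'$, which $\Upsilon_i$ conjugates to $B_l$. This proves (a).

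Spherical functionals are fixed by $T_\bullet$. Therefore $f\mathbf s$ is spherical whenever $f$ is.

**(b) For spherical $f$, we have $(f\otimes1)\Delta(\mathbf s)=f\mathbf s\otimes\mathbf s$.** By (F4), we must show that
$$D=(f\otimes1)\Delta(\Upsilon_i)\Theta_{w_J}-f\Upsilon_i\otimes\Upsilon_i$$
vanishes. We claim that both terms of $D$ satisfy
$$(1\otimes B_k)D=D\,\bar\Delta(B_k')\qquad(k\in J).$$
For the first term, use $(f\otimes1)\Delta(B_k)=f\otimes B_k$ with (F2) and (F4). For the second, $\sigma\tau(U_J^\imath)$ is a right coideal for $\bar\Delta$, and it acts on $f\Upsilon_i$ by the counit.

Suppose $D\ne0$. Take a nonzero component $D_\nu\in V^*\otimes (U_J^+)_\nu$ of minimal height. In both $1\otimes B_k$ and $\bar\Delta(B_k')$, the only term whose second leg lowers weights is $1\otimes F_k$. So $[1\otimes F_k,D_\nu]=0$ for all $k\in J$. This forces $\nu=0$ [Lu, 1.2.15]. But $D_0=0$.

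**(c) We have $f_\lambda\mathbf s=f_\lambda$.** By (a), $f_\lambda\mathbf s=c(\lambda)f_\lambda$ for some scalar $c(\lambda)$. By (b), $c(\nu)=c(\lambda)c(\mu)$ whenever $f_\lambda\otimes f_\mu$ is nonzero on a summand $L(\nu)$. Taking $\nu=\lambda+\mu$ shows that $c$ extends to a character of $\breve X$.

We next show $c(\bar\alpha_i)=1$. Take $\lambda_i>0$ and $v=F_iT_\bullet^{-1}(F_{\tau i})v_\lambda$. The equation $f_\lambda(B_iT_\bullet^{-1}(F_{\tau i})v_\lambda)=0$ shows that $f_\lambda(v)\ne0$. The vector
$$v_\lambda\otimes v-q^{(\bar\alpha_i,\lambda)}\,v\otimes v_\lambda$$
is killed by $U^+_{\bar\alpha_i}$, so it has no component in $L(2\lambda)$. It is not killed by $f_\lambda\otimes f_\lambda$, which is supported on $2\lambda+\mathbb Z\bar\alpha_i$. So $f_\lambda\otimes f_\lambda$ is nonzero on a summand $L(2\lambda-\bar\alpha_i)$, and $c(\bar\alpha_i)=1$.

For $\lambda\in\breve X$ write
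$$r_i\lambda=\lambda-m_i(\lambda)\bar\alpha_i .$$
Then $m_i(\lambda)\in\mathbb Z$ and $m_i(\bar\alpha_i)=2$. If $m_i(\lambda)=0$, then $L(\lambda)$ is one-dimensional and $c(\lambda)=\chi(\lambda)=1$. Hence $c(\lambda)=1$ whenever $m_i(\lambda)$ is even, and $c^2=1$.

In type AIV, $m_i(\lambda)=2\lambda_i$, so we are done. Otherwise, conjugation by $a^{-1}$ reduces us to the parameters (2.1) for $J$. Evaluating at $T_{w_J}^{-1}v_\lambda$ gives $1=c(\lambda)f_\lambda(T_{w_J}^{-1}v_\lambda)$. Now specialize $q^{1/2}$ to $1$. Since $n_{w_J}=n_{r_i}n_{w_\bullet}\in K$, the sign $c(\lambda)$ is $1$.

Together, (b) and (c) give (3.2). ∎

## 5. Proof of Theorem A

Put $\mathsf T_w=aT_wa^{-1}$. For homogeneous $x\in U^\imath$, the element
$$\mathbf T_i(x)=\mathbf t_ix\mathbf t_i^{-1}=\Upsilon_i\mathsf T_{r_i}(x)\Upsilon_i^{-1}\in\widehat U$$
is a homogeneous stabilizer. By Proposition 3.2 it lies in $U^\imath$. So $\mathbf T_i$ is an injective endomorphism. The identity $\mathbf T_i(x)\Upsilon_i=\Upsilon_i\mathsf T_{r_i}(x)$ holds weight by weight in $U$, hence on all integrable modules.

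**Surjectivity.** Proposition 3.2 for $J$ shows that $T_\bullet^{\pm1}$ preserves $U_J^\imath$. With step (a) above, this gives $\mathbf T_i(U_J^\imath)=U_J^\imath$.

Grade $U$ by $\deg E_k=1=-\deg F_k$ for $k\notin J$, with $U_J$ in degree zero. Write $x_{\rm low}$ for the component of lowest degree. By (F1), an element of $U^\imath$ with no component of negative degree lies in $U_J^\imath$. To see this, consider the longest words $\mathbf j$ among those with the most letters outside $J$.

Let $j\notin J$. By (F2), there is $x\in U^\imath$ with $\mathbf T_i(B_j)\Upsilon=\Upsilon\,\sigma\tau(x)$. The lowest components give
$$\Upsilon_i\mathsf T_{r_i}(F_j)=\Upsilon_i\,\sigma\tau(x_{\rm low}).$$
Since $\sigma T_{r_i}\sigma=T_{r_i}^{-1}$, we get $x_{\rm low}=c\,\mathsf T_{r_i}^{-1}(F_{\tau j})$ with $c\ne0$. As $F_{\tau j}$ commutes with $\Upsilon_i$, it follows that $\mathbf T_i(x)_{\rm low}=cF_{\tau j}$. Therefore $\mathbf T_i(x)-cB_{\tau j}\in U_J^\imath$, and $B_{\tau j}$ is in the image. This proves (1).

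**Braid relations.** For a reduced word $\underline w=r_{i_1}\cdots r_{i_m}$, we have
$$\mathbf t_{i_1}\cdots\mathbf t_{i_m}=\Upsilon_{\underline w}\mathsf T_w,\qquad \Upsilon_{\underline w}=\Upsilon_{i_1}\mathsf T_{r_{i_1}}(\Upsilon_{i_2})\cdots .$$
By (F3), each initial subword sends the simple roots of the next $J$ to positive roots. So $\Upsilon_{\underline w}$ is a series in $U^+$, with weights in $\breve Q$ and constant term $1$.

For two reduced words of $w$, the ratio $\Upsilon_{\underline w}\Upsilon_{\underline w'}^{-1}$ is a stabilizer. By Proposition 3.2 it lies in $U_\bullet^+$. Since $Q_\bullet\cap\breve Q=0$, it equals $1$. Also $\Upsilon_i$ and $a$ commute with $U_\bullet$, so $\mathbf t_iT_j\mathbf t_i^{-1}=T_{j'}$ when $j$ is black and $r_i\alpha_j=\alpha_{j'}$. This proves (2).

For (3), we have $T_w(F_j)=F_k$ and $T_w(E_{\tau j})=E_{\tau k}$, and $T_w$ commutes with $T_\bullet$. Hence $\mathbf T_w(B_j)-a(\alpha_j-\alpha_k)B_k$ is a stabilizer in $\widehat U^{\ge0}$. Its degree $-\alpha_k$ is not in $Q_\bullet+\breve Q$, so it is zero. ∎

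**The universal version.** The Drinfeld double of [WZ1] embeds in $U\otimes\mathbb F[Q]$ by
$$E_k\mapsto E_k,\quad F_k\mapsto F_ke^{\alpha_k},\quad K_k\mapsto K_ke^{\alpha_k},\quad K_k'\mapsto K_k^{-1}e^{\alpha_k}.$$
Its braid operators become $T_w\otimes w$. Take $\varsigma_i=1$. Give $U'=\langle E_k,F_k,K_k^{\pm1}\rangle$ the $Q/2Q$-valued parity in which $E_k$ is even and $F_k,K_k$ have parity $\alpha_k$.

The universal algebra $\widetilde U^\imath$ is spanned by the $xe^\nu$, where $x\in U^\imath\cap U'$ has parity $\nu$ and weights in $-\nu+Q_\bullet+\breve Q$. Indeed, its generators have this form. The converse follows from (F1), because $e^\nu\in\widetilde U^\imath$ for $\nu\in2Q\cap(Q_\bullet+\breve Q)$.

This description is invariant under $(\mathbf T_i\otimes r_i)^{\pm1}$. So we obtain the braid group action on $\widetilde U^\imath$. After rescaling the $e^{\alpha_k}$, its intertwining relation with $\Upsilon_i$ is the one that defines the symmetries in [WZ1, Theorem B].

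## 6. Proof of Theorem B

In the next two lemmas, $V$ and $W$ are finite-dimensional $U_J$-modules.

**Lemma 6.1.** *A stabilizer commutes with every graded $U_J^\imath$-linear map $\varphi:V\to W$.*

*Proof.* Choose the dual $W^*$ for which $\mathrm{ev}:W\otimes W^*\to\mathbb F$ and $\mathrm{coev}:\mathbb F\to W^*\otimes W$ are $U_J$-linear. Then $f=\mathrm{ev}\circ(\varphi\otimes1)$ is spherical, and $\varphi=(f\otimes1)(1\otimes\mathrm{coev})$. ∎

The next lemma is in the spirit of [Wa].

**Lemma 6.2.** *Every homogeneous $w\in W$ equals $\varphi(\eta)$ for some such map $\varphi$ and some weight vector $\eta\in V$ with $U_J^+\eta=U_\bullet^+\eta$.*

*Proof.* Suppose first that the black $E_j$ kill $w$. Choose a weight $\mu$ in the class of $w$ with $\mu_i,\mu_{\tau i}$ large. By (3.1), there is a graded map $M(\mu)\to W$ sending $v_\mu$ to $w$. It factors through $L(\mu)$ if it kills each $F_k^{\mu_k+1}v_\mu$. This is clear for black $k$. For white $k$ there are two cases.

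If $\theta\alpha_k\ne-\alpha_k$, then $\alpha_k$ has infinite order in $X_\imath$. For large $\mu_k$, the class of the singular vector does not occur in $W$.

If $\theta\alpha_k=-\alpha_k$, then $B_k=F_k+\varsigma_kE_kK_k^{-1}$. The singular vector is $P_n(B_k)v_\mu$, where $n=\mu_k$ and $P_n$ is the characteristic polynomial of $B_k$ on the simple $U_q(\mathfrak{sl}_2)$-module of highest weight $n$. It is well known that its roots are $c[n]_k,c[n-2]_k,\dots,c[-n]_k$, with $c\ne0$ independent of $n$. The class of $w$ fixes the parity of $n$. So $P_n(B_k)w=0$ for large $n$.

In general write $w=\sum x_bw_b$, with $w_b$ as above and $x_b\in U_\bullet^-$ of weight $-\nu_b$. Take $\eta=\sum x_bv_{\mu+\nu_b}\in\bigoplus_b L(\mu+\nu_b)$. ∎

For such $\eta$ we have $U_J\eta=U_J^-U_\bullet^+\eta$. Replacing $F_k$ by $B_k$ and inducting on the length of a monomial gives $U_J\eta=U_J^\imath\eta$. Hence
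$$\mathbf t_i^{\pm1}w=\varphi(\mathbf t_i^{\pm1}\eta)\in U_J^\imath w .$$
So graded submodules are preserved. Applying this to the graph of a homomorphism finishes (1).

For (2) we use three results of [BW].

- The series $\Upsilon_i$ has coefficients in ${}_{\mathcal A}U^+$.
- The algebra ${}_{\mathcal A}\dot U^\imath$ consists of the elements of $\dot U^\imath$ that preserve ${}_{\mathcal A}\dot U$. Equivalently, they preserve the standard lattices of all ${}^\omega L(\lambda)\otimes L(\mu)$.
- It contains $\imath$divided powers with $B_k^{(n)}1_\lambda\in F_k^{(n)}1_\lambda+\sum_{m<n}F_k^{(m)}\,{}_{\mathcal A}U^+1_\lambda$.

Write $\mathbf t_i=\Upsilon_i\chi T_{r_i}$. Here $\chi(\lambda)=a_i^{d_i(\lambda)}$ with $d_i(\lambda)=m_i(\lambda-\theta\lambda)$. Let $d_i(\breve X)=e_i\mathbb Z$ with $e_i>0$. For $\lambda\in\breve X^+$, the equation $f_\lambda\mathbf t_i=f_\lambda$ gives $\chi(\lambda)=f_\lambda(T_{r_i}^{-1}v_\lambda)\in\mathbb Q(q)$. So $a_i^{e_i}\in\mathbb Q(q)$. Since $a_i^4\in\pm q^{\mathbb Z}$, we get $a_i^{e_i}\in\pm q^{\mathbb Z}$.

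Put $\xi_i(\lambda)=a_i^{-\varrho}$, where $\varrho$ is the remainder of $d_i(\lambda)$ modulo $e_i$. This is a function on $X_\imath$, and $\xi_i\chi$ takes values in $\mathcal A^\times$. Hence $(\xi_i\mathbf t_i)^{\pm1}$ preserves all ${}_{\mathcal A}\dot U_J$-submodules of integrable $U_J$-modules. By Theorem A and the second result above, $\xi_i\mathbf t_i$ normalizes ${}_{\mathcal A}\dot U^\imath$.

The induction used for (1), now with $\imath$divided powers, gives ${}_{\mathcal A}\dot U_J\,\eta={}_{\mathcal A}\dot U_J^\imath\,\eta$. So $(\xi_i\mathbf t_i)^{\pm1}w\in{}_{\mathcal A}\dot U^\imath w$.

Finally, rescaling multiplies the product along a reduced word by $\prod_b\xi_{i_b}\circ w_{b-1}^{-1}$, where $w_b=r_{i_1}\cdots r_{i_b}$. The $b$-th factor depends only on $a_{i_b}$ and the root $w_{b-1}\bar\alpha_{i_b}$. The two sides of a braid relation give the same roots, with the same labels if the order is even. For order $3$, neither node has type AIV and the roots have equal length. The hypothesis then gives $z_i=z_j$, and we choose $a_i=a_j$. ∎

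## 7. Three lemmas on irregular connections

Operators here act on a finite-dimensional complex space, and all estimates are coefficientwise in $\hbar$. Let $R\to\infty$ and $\varepsilon=1/R$. Write $\approx$ for equality up to $O(R^{-c})$ for some $c>0$. Factors of size $O(\log^NR)$ do not affect this relation. We use one comparison principle.

> Suppose the forms $\beta,\beta'$ on a path have $L^1$-norm $O(\log R)$, and $\beta-\beta'$ has a primitive that is uniformly $O(R^{-c})$. Then the transports of $d-\hbar\beta$ and $d-\hbar\beta'$ agree up to $\approx$.

This follows from Duhamel's formula and one integration by parts. We apply it after gauging away the constant part of a connection, whose exponential is bounded on all our paths. It lets us discard terms of $L^1$-norm $O(R^{-c})$. It also lets us discard *oscillating* terms $e^{\mathrm imz}\varphi(z)\,dz$, with $m\ne0$ real and $\varphi$ monotone of size $O(R^{-c})$.

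Let $u=\mathrm iH$, where $H$ is any diagonalizable operator with real eigenvalues. Let $A^0$ be the component of $A$ of $H$-weight zero. Consider
$$F'=(u+\hbar A/z)F. \tag{7.1}$$
It has a solution $F_0=(1+O(z))z^{\hbar A}$ near $0$. On $\operatorname{Re}z\ge0$ it has a solution $F_\infty=Y(z)e^{uz}z^{\hbar A^0}$ with $Y=1+O(1/z)$. Indeed, take $Y=\sum\hbar^nY_n$ with $Y_0=1$ and
$$Y_n(z)=-\int_0^\infty e^{-s\operatorname{ad}u}\big(AY_{n-1}-Y_{n-1}A^0\big)(z+s)\,\frac{ds}{z+s}.$$
For $n=1$ the integrand oscillates, and for $n>1$ it is $O(|z+s|^{-2})$.

Define $\mathcal C(u,A)$ by $F_0=F_\infty\,\mathcal C(u,A)$. The transport from $\varepsilon$ to $R$ is then
$$\approx e^{uR}R^{\hbar A^0}\,\mathcal C(u,A)\,\varepsilon^{-\hbar A}. \tag{7.2}$$
The coefficients of $\mathcal C(u,A)$ lie in the algebra generated by $u$ and $A$. Adding to $u$ or $A$ an operator that commutes with both does not change $\mathcal C(u,A)$.

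**Lemma 7.1.** *The operator $S=\mathcal C(-u,A)\,q^{A}\,\mathcal C(u,A)^{-1}$ equals $q^{A^0}$ plus terms of positive $H$-weight.*

*Proof.* Let $\tilde F_\infty$ be the solution for $-u$. On the ray $z=\mathrm it$ with $t>0$, we have $F_\infty(z)=\tilde F_\infty(-z)S$. Hence
$$e^{-tH}z^{\hbar A^0}\,(q^{-A^0}S-1)\,z^{-\hbar A^0}e^{tH}=O(1/t).$$
So the components of $q^{-A^0}S-1$ of weight $\le0$ vanish. ∎

Next let $u,v$ be commuting diagonalizable operators with imaginary eigenvalues. Let $\ell_k=a_kx+b_ky$ be pairwise non-proportional, with $a_k,b_k>0$. On the quadrant $x,y>0$ consider
$$d-u\,dx-v\,dy-\hbar\Big(A\,d\log x+B\,d\log y+\sum_k D_k\,d\log\ell_k\Big).$$
Put $D=\sum D_k$. Assume $[v,A]=[u,B]=[b_ku-a_kv,D_k]=0$, and assume that $A+B+D$ commutes with each residue. Then the connection is flat.

The system without $u\,dx+v\,dy$ has solutions
$$G_1\sim x^{\hbar A}y^{\hbar(B+D)}\quad(x\ll y),\qquad G_2\sim x^{\hbar(A+D)}y^{\hbar B}\quad(y\ll x).$$
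Define $\Phi$ by $G_1=G_2\Phi$. Nonzero $(u,v)$-weights of different residues are non-proportional, so the weight zero parts of the residues also form a flat system. It defines $G_1^0$, $G_2^0$ and $\Phi^0$ in the same way.

**Lemma 7.2.** $\ \Phi^0\,\mathcal C(u,A)\,\mathcal C(v,B+D)=\mathcal C(v,B)\,\mathcal C(u,A+D)\,\Phi$.

*Proof.* We compare two paths from $p=(\varepsilon^2,\varepsilon)$ to $p'=(R^2,R)$.

The first is $p\to(\varepsilon^2,R^2)\to(R,R^2)\to(R^2,R^2)\to p'$. On its first two segments the system is (7.1) for $(v,B+D)$ and for $(u,A)$, up to terms of $L^1$-norm $O(1/R)$. The operator $A$ commutes with $v$ and $B+D$. The operators $v$ and $B^0+D^0$ commute with $u$ and $A$. So by (7.2), the transport to $(x,y)=(R,R^2)$ is
$$\approx e^{xu+yv}\,G_1^0(x,y)\,\mathcal C(u,A)\,\mathcal C(v,B+D)\,G_1(p)^{-1}.$$
On the last two segments, all components of nonzero weight are oscillating terms of size $O(1/R)$. So this formula remains valid at $(x,y)=p'$.

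The second path is $p\to(\varepsilon,\varepsilon^2)\to(R^2,\varepsilon^2)\to p'$. On its first segment $u\,dx+v\,dy$ is negligible. The other two segments are treated as above, with $x$ and $y$ exchanged. The transport to $(x,y)=p'$ is
$$\approx e^{xu+yv}\,G_2^0(x,y)\,\mathcal C(v,B)\,\mathcal C(u,A+D)\,\Phi\,G_1(p)^{-1}.$$
The two transports are equal by flatness. Let $R\to\infty$. ∎

Finally, return to $\mathfrak a$, $u$ and $\gamma_i$ of §2.3. Let $\mathfrak a$ act diagonalizably with real weights. Suppose $d-\hbar\sum t_\alpha\,d\log\alpha$ is flat, where $t_\alpha$ has weights in $\mathbb R\alpha$. As before, the weight zero parts $t_\alpha^0$ define a flat connection. Let $P$ and $P^0$ be the two transports along $\gamma_i$, and put $t=\sum t_\alpha$. Call an operator *$i$-positive* if its weights lie in $\mathbb R_{>0}\,\alpha_i|_{\mathfrak a}$.

**Lemma 7.3.** *The operator $\mathcal C(r_iu,t)\,P\,\mathcal C(u,t)^{-1}-P^0$ is $i$-positive.*

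*Proof.* Let $dx$ be the tautological $\mathfrak a$-valued form. Since $[dx,t_\alpha]$ is a multiple of $d\alpha$, the connection $d-dx-\hbar\sum t_\alpha\,d\log\alpha$ is flat. Contracting the curvatures of the two logarithmic connections with the Euler field shows that $t$ commutes with $P$, and $t^0$ with $P^0$.

We compute the transport along $R\gamma_i$ in two ways, with $e^x$ gauged away. First go radially in to $\varepsilon u$, then along $\varepsilon\gamma_i$, then radially out. By (7.2) the result is
$$\approx R^{\hbar t^0}\,\mathcal C(r_iu,t)\,P\,\mathcal C(u,t)^{-1}R^{-\hbar t^0}.$$

Now follow $R\gamma_i$ itself. Parametrize it as $\frac R2(u+r_iu)+\frac z2(u-r_iu)$ with $|z|\le R$, using a detour of radius $1$. For $|z|\ge\sqrt R$, all terms of nonzero weight vanish or oscillate, so we may use the weight zero connection. For $|z|\le\sqrt R$, the roots not proportional to $\alpha_i|_{\mathfrak a}$ contribute $O(R^{-1/2})$. What remains is (7.1), with $A$ the residue on the wall. By Lemma 7.1, its transport is $\approx q^{A^0}$ plus $i$-positive terms.

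The total is therefore $\approx P^0$ plus $i$-positive terms. Compare the other weight components and let $R\to\infty$. ∎

## 8. Proof of Theorem C

For a reductive group $G'$, let $\mathcal U(G')=\mathcal O(G')^*[[\hbar]]$. This is the product of the algebras $\operatorname{End}(V)[[\hbar]]$ over the simple modules. Let $\Delta_0$ be the classical coproduct. Numerical subscripts denote tensor legs.

Let $\Omega_{\mathfrak s}$ and $C_{\mathfrak s}$ be the Casimir tensor and Casimir element of a nondegenerate subspace $\mathfrak s\subset\mathfrak g$, and let $\Omega=\Omega_{\mathfrak g}$. Put $\mathfrak l=\mathfrak m\oplus\mathfrak a=\mathfrak h+\mathfrak g_\bullet$.

### Step 1. The quantum group

Put
$$\mathcal J=\mathcal C(u_2,\Omega),\qquad \mathcal J_\bullet=\mathcal C(\mathrm i(\rho_\bullet^\vee)_2,\Omega_{\mathfrak l})\in\mathcal U(G_\bullet\times G_\bullet),\qquad \mathcal F=\mathcal J_\bullet\mathcal J .$$
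Apply Lemma 7.2 to $(u_2+u_3,\,u_3)$, with residues $\Omega_{12},\Omega_{23},\Omega_{13}$ along $x,y,x+y$. It gives
$$\Phi_{\mathfrak l}\,\mathcal J_{12}\mathcal J_{12,3}=\mathcal J_{23}\mathcal J_{1,23}\,\Phi_{\mathfrak g},$$
where $\Phi_{\mathfrak l},\Phi_{\mathfrak g}$ are the Knizhnik–Zamolodchikov associators. Likewise $\mathcal J_\bullet$ relates $\Phi_{\mathfrak l}$ to $\Phi_{\mathfrak h}=1$. Since $\mathcal J$ commutes with $\Delta_0(\mathfrak l)$, we obtain
$$\mathcal F_{12}\mathcal F_{12,3}=\mathcal F_{23}\mathcal F_{1,23}\,\Phi_{\mathfrak g}. \tag{8.1}$$

Order weights $\nu$ lexicographically by $(\nu(H),\nu(\rho_\bullet^\vee))$. We have $\mathcal J_{21}=\mathcal C(-u_2,\Omega)$, and similarly for $\mathcal J_\bullet$. Two uses of Lemma 7.1 show that $\mathcal F_{21}q^\Omega\mathcal F^{-1}$ equals $q^{\Omega_{\mathfrak h}}$ plus terms whose second leg has positive weight. The universal R-matrix $\mathcal R=q^{\Omega_{\mathfrak h}}\Theta_{w_0}^{-1}$ has the same form.

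Drinfeld's theorem [Dr] gives weight-preserving identifications $V_q=V[[\hbar]]$, equal to the identity modulo $\hbar$, and a solution $\mathcal F'\equiv1$ of (8.1) such that
$$\Delta=\mathcal F'\Delta_0\mathcal F'^{-1},\qquad \mathcal R=\mathcal F'_{21}\,q^\Omega\,\mathcal F'^{-1}.$$
We claim that one can take $\mathcal F'=\mathcal F$.

Suppose $\mathcal F'-\mathcal F=\hbar^nj+\cdots$. By (8.1), $j$ is a 2-cocycle. It has total weight zero. Comparing R-matrices shows that $j_{21}-j$ has only positive weights in its second leg. Being antisymmetric, it vanishes.

So $j$ defines a commutative square-zero extension of $\mathcal O(G)$. This extension splits because $G$ is smooth. Thus $j=\Delta_0y-y_1-y_2$, and we may take $y$ of weight zero. Changing the identifications by $1+\hbar^ny$ removes $j$. Induction proves the claim.

### Step 2. The monodromy at infinity

Choose root vectors with $(e_\beta,e_{-\beta})=1$. The weights of $\kappa_\alpha$ are $0$ and $\pm2\alpha$, and
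$$\kappa_\alpha^0=\tfrac12\sum_{\beta|_{\mathfrak a}=\alpha}(e_\beta e_{-\beta}+e_{-\beta}e_\beta).$$
These elements commute with $\mathfrak l$. Let $M_i=P^0(\gamma_i)^{-1}n_{r_i}$ be the monodromy operators of the connection they define. The $M_i$ satisfy the braid relations. We show that one can arrange $M_i=T_{r_i}$.

Apply Lemma 7.3 to $t_\alpha=\Delta_0(\kappa_\alpha^0)$, with $\mathfrak a$ acting on the second leg. Then $t_\alpha^0=\kappa_\alpha^0\otimes1+1\otimes\kappa_\alpha^0$. Also $t-\Omega$ commutes with $u_2$ and $\Omega$, so $\mathcal C(u_2,t)=\mathcal J$. The operator $M_i\otimes M_i$ commutes with $\mathcal J_\bullet$, since $r_i$ fixes $\rho_\bullet^\vee$. We conclude that $N=M_i$ satisfies
$$\Delta(N)=L\,(N\otimes N),$$
where $L$ has total weight zero and $L-1$ is $i$-positive in the second leg. By (F4), $N=T_{r_i}$ satisfies an equation of the same kind.

This determines $L$. Let $\mathcal R^{(i)}$ and $\mathcal R^0$ be the parts of $\mathcal R$ whose second leg has $\mathfrak a$-weight in $\mathbb R\alpha_i|_{\mathfrak a}$ and equal to $0$, respectively. From $\mathcal R\Delta(N)=\Delta^{\rm op}(N)\mathcal R$ we get
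$$\mathcal R^{(i)}L=L_{21}\,(N\otimes N)\mathcal R^{(i)}(N\otimes N)^{-1}.$$
The second-leg weights are $\ge0$ on the left and $\le0$ on the right. Hence $L=(\mathcal R^{(i)})^{-1}\mathcal R^0$ in both cases.

So $M_iT_{r_i}^{-1}$ is grouplike, of weight zero, and $\equiv1$. The first nonconstant coefficient of such an element is primitive, hence lies in $\mathfrak h$. By induction on the order, $M_i=e^{x_i}T_{r_i}$ with $x_i\in\hbar\mathfrak h[[\hbar]]$.

Both $M_i^2$ and $T_{r_i}^2$ act on $v_\lambda$ as $q^{-\sum(\beta,\lambda)}n_{r_i}^2$, where $\beta$ runs over the inversions of $r_i$. For $M_i^2$, this follows from the scalar action of the $\kappa_\alpha^0$ on $v_\lambda$. For $T_{r_i}^2$, it follows from [Lu, 5.2.2]. Hence $x_i+r_ix_i=0$.

The classical and quantum diagram automorphisms $\tau,\tau_q$ of $\mathcal U(G)$ agree on $\mathfrak h$, and both fix $\mathcal R$. So $\tau\tau_q^{-1}$ fixes each $F_k\otimes E_k$. It therefore equals $\operatorname{Ad}e^{x_\tau}$ for some $x_\tau\in\hbar\mathfrak h[[\hbar]]$. Both automorphisms are involutions, $\tau$ fixes $M_i$, and $\tau_q$ fixes $T_{r_i}$.

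Together with the braid relations, these facts say that $(x_i,x_\tau)$ is a 1-cocycle of the finite group $W^\circ\times\langle\tau\rangle$. It is therefore a coboundary. After changing the identifications by some $e^x$ with $x\in\hbar\mathfrak h[[\hbar]]$, which does not affect $\mathcal F$, we have
$$M_i=T_{r_i},\qquad\tau=\tau_q .$$

We also record that $q^{-\Omega_{\mathfrak h}}\mathcal R^0=q^{-\Omega_{\mathfrak h}}(\mathcal J_\bullet)_{21}q^{\Omega_{\mathfrak l}}\mathcal J_\bullet^{-1}$ lies in $\mathcal U(G_\bullet\times G_\bullet)$. Taking its $\alpha_j$-component gives
$$E_j,F_j\in\mathcal U(G_\bullet)\qquad(j\in I_\bullet). \tag{8.2}$$

### Step 3. A coideal subalgebra

Put
$$g=2^{\hbar C_{\mathfrak a}/2}\,\mathcal C(u,C_{\mathfrak k}),\qquad \mathcal B=g\,\mathcal U(K)\,g^{-1}.$$
The element $g$ commutes with $\mathfrak m$ and with $T^\theta$. Apply Lemma 7.3 to $t_\alpha=\kappa_\alpha$, for which $t=C_{\mathfrak k}-C_{\mathfrak m}$. It gives
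$$g\mu_ig^{-1}=S_i\,T_{r_i},\qquad S_i-1\ \text{ $i$-positive}. \tag{8.3}$$

Now apply Lemma 7.2 to $(u_1+u_2,\,u_2)$, with residues
$$(C_{\mathfrak k})_1,\quad\Omega,\quad(C_{\mathfrak k})_2,\quad\Omega_{\mathfrak k}-\Omega_{\mathfrak p}\qquad\text{along}\qquad x,\quad y,\quad x+y,\quad 2x+y .$$
The residues are $K$-invariant and sum to $\Delta_0(C_{\mathfrak k})$. The last one commutes with $u_1-u_2$, because $\theta u=-u$. So the hypotheses hold.

The weight zero parts commute with one another, so $\Phi^0=2^{\hbar(\Omega_{\mathfrak m}-\Omega_{\mathfrak a})}$. The lemma becomes
$$\mathcal F\,\Delta_0(g)\,\Phi=g_1Z,\qquad Z=\mathcal J_\bullet\,2^{\hbar(\Omega_{\mathfrak m}+(C_{\mathfrak a})_2/2)}\,\mathcal C\big(u_2,\,2\Omega_{\mathfrak k}+(C_{\mathfrak k})_2\big).$$
Here $Z\in\mathcal U(K\times G)$, and $\Phi$ commutes with the diagonal action of $K$. Thus $\Delta(\mathcal B)\subset g_1\,\mathcal U(K\times G)\,g_1^{-1}$. Every $\mathcal B$-invariant functional $f'$ therefore satisfies
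$$(f'\otimes1)\Delta(b)=f'\otimes b\qquad(b\in\mathcal B). \tag{8.4}$$

### Step 4. The two families of spherical functionals agree

By the Cartan–Helgason theorem, the $K$-invariant functionals on simple $G$-modules are the multiples of the $\bar f_\lambda$, for $\lambda\in\breve X^+$. Let $f_\lambda'$ be $\bar f_\lambda g^{-1}$, rescaled so that $f_\lambda'(v_\lambda)=1$. We show that $f_\lambda'=f_\lambda$. Suppose they agree modulo $\hbar^n$ for all $\lambda$, where $n\ge1$.

The matrix coefficients $f_\lambda\otimes v$ span a subalgebra of the quantum function algebra. By (8.4), so do the $f_\lambda'\otimes v$. Both subalgebras are direct summands and reduce to $\mathcal O(K\backslash G)$. Write the map $f_\lambda\otimes v\mapsto f_\lambda'\otimes v$ as $1+\hbar^n\delta+\cdots$. Then $\delta:\mathcal O(K\backslash G)\to\mathcal O(G)$ satisfies the Leibniz rule modulo $\mathcal O(K\backslash G)$.

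Subtracting the left $K$-average turns $\delta$ into a derivation. Evaluating at the identity gives a tangent vector $p\in\mathfrak p$. It is uniquely determined by
$$\hbar^{-n}(f_\lambda'-f_\lambda)\big|_{\hbar=0}\in\bar f_\lambda\circ p+\mathbb C\bar f_\lambda\qquad\text{for all }\lambda. \tag{8.5}$$

By (8.2), both families are killed by the black $E_j,F_j$. So $p$ commutes with $\mathfrak g_\bullet$.

Let $\Gamma$ be the group of automorphisms $\operatorname{Ad}(t)\tau^e$, with $t\in T$ and $e\in\{0,1\}$, that preserve $\mathfrak k$. The condition is $t(\bar\alpha_i)\epsilon_{\tau^ei}=\epsilon_i$ for all white $i$. So $\Gamma$ preserves $U^\imath$. It also fixes $g$. Hence $\Gamma$ fixes $p$.

*These two invariance properties force $p\in\mathfrak a$.* The group $\Gamma$ contains $\operatorname{Ad}(t)$ for every $t$ trivial on $\breve Q$. So the root components of $p$ belong to roots $\beta\in\breve Q$, and such roots are $\tau$-fixed. If one occurs, then $e_\beta$ is $\Gamma$-invariant and commutes with $\mathfrak g_\bullet$. The $n_{r_i}$ normalize $\Gamma$ and $\mathfrak g_\bullet$. Every restricted root is $W^\circ$-conjugate to a simple one or its double, so we may assume $\beta=\bar\alpha_i$. Put $\alpha=\alpha_i|_{\mathfrak a}$. There are three cases.

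- If $\tau i=i$, then $([x,y],e_{-\beta})$ is a nonzero invariant alternating form on the simple $\mathfrak g_\bullet$-module $\mathfrak g_\alpha$. This is impossible, because $\langle2\rho_\bullet^\vee,\alpha_i\rangle$ is even.
- If $i\ne\tau i$ are isolated in $J$, then $\bar\alpha_i$ is not a root.
- In type AIV with component $A_n$, we have $\tau e_\beta=(-1)^{n+1}e_\beta$ and $\epsilon_i/\epsilon_{\tau i}=(-1)^n$. So the elements $\operatorname{Ad}(t)\tau\in\Gamma$ act on $e_\beta$ by $-1$.

Each case is a contradiction, so $p\in\mathfrak a$.

Now $f_\lambda$ is fixed by $\Upsilon_iT_{r_i}$, by Proposition 4.1. Also $f_\lambda'$ is fixed by $S_iT_{r_i}$, by (8.3). Both $\Upsilon_i$ and $S_i$ fix $v_\lambda$. So both functionals vanish on $v_\lambda-T_{r_i}^{-1}v_\lambda$.

Equation (8.5) then gives $\lambda(p)=(r_i\lambda)(p)$ for all $i$ and all $\lambda\in\breve X^+$. Thus $p$ is $W^\circ$-invariant, so $p=0$. By the normalization at $v_\lambda$, the functionals agree modulo $\hbar^{n+1}$. Induction gives $f_\lambda'=f_\lambda$.

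### Step 5. Conclusion

By (8.4) and Step 4, $\mathcal B$ consists of stabilizers. Conversely, take a stabilizer in $\mathcal U(G)$. By the argument of Lemma 6.1, its reduction modulo $\hbar$ commutes with all $K$-linear maps. So the reduction lies in $\mathcal O(K)^*$. Subtracting an element of $\mathcal B$, dividing by $\hbar$ and repeating shows that the stabilizer lies in $\mathcal B$.

In particular $U^\imath_\hbar\subset\mathcal B$. On each $V$, both algebras reduce to the image of $U(\mathfrak k)$. By Nakayama's lemma their images are equal. This proves (1), with $\phi=g$.

For (2), it remains by (8.3) to show $S_i=\Upsilon_i$. Enlarge $V$ so that $\theta$ is implemented by an operator $\vartheta$ on $V$. Then $\vartheta$ commutes with $K$ and reverses $\mathfrak a$-weights. By (1), $g\vartheta g^{-1}$ is a graded $U^\imath$-endomorphism, so it commutes with $\mathbf t_i$ by Theorem B. It also commutes with $g\mu_ig^{-1}$. Hence it commutes with
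$$y=\mathbf t_i\,(g\mu_ig^{-1})^{-1}-1=\Upsilon_iS_i^{-1}-1\in\operatorname{End}(V)((\hbar)).$$
The operator $y$ is $i$-positive. If $y\ne0$, its leading coefficient is a nonzero $i$-positive operator that commutes with $\vartheta$. This is impossible, since $\vartheta$ reverses weights.

Therefore the rank one quasi K-matrix $\Upsilon_i$ is the Stokes factor $S_i$, and
$$g\mu_ig^{-1}=\Upsilon_iT_{r_i}=\mathbf t_i .\qquad∎$$
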